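\documentclass{article}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\def\E{{\mathbb E}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\one{{\mathbf 1}}
\def\cost{\mathrm{cost}}
\def\val{\mathrm{val}}
\def\len{\mathrm{len}}
\def\err{\mathrm{err}}
\def\Var{\mathrm{Var}}
\def\leaves{\mathtt{leaves}}
\def\half{\mbox{\sc DenseHalf}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{A growing inapproximability bound for hierarchical clustering\\ and uniform sparsest cut}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Dasgupta's cost function for hierarchical clustering can be approximated within $O(\sqrt{\log n})$. Recent work rules out constant ratios but gives no rate of growth. We show that the ratio must be $\Omega(\sqrt{\log\log n}/\log\log\log n)$ unless NP has quasi-polynomial time algorithms. The same bound holds for uniform sparsest cut, minimum bisection and minimum linear arrangement. The proof is a self-contained amplification of a $1+\delta$ gap for densest subgraph.
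\end{abstract}

\section{Introduction}

A {\it hierarchical clustering} of $n$ points is a rooted tree with the points at its leaves. When the data is a graph $G=(V,E,w)$ whose weights measure similarity, Dasgupta~\cite{D16} proposed judging such a tree by
$$ \cost_G(T)=\sum_{\{i,j\}\in E} w_{ij}\,|\leaves(T[i\vee j])|, $$
where $T[i\vee j]$ is the smallest subtree containing $i$ and $j$.

With an objective in hand, one can ask how well an efficient algorithm can possibly do. Recursive splitting along approximate sparsest cuts achieves a ratio of $O(\sqrt{\log n})$~\cite{CC17,CKMM19}, and this has stood for a decade. From below, constant ratios have recently been excluded. That leaves room for an algorithm with a ratio like $\log^* n$, which would be as good as constant on any real data set.

We exclude such algorithms. Unless NP can be solved in time $2^{(\log n)^{O(1)}}$, every polynomial-time algorithm for minimizing the cost has ratio
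$$ \Omega\left(\frac{\sqrt{\log\log n}}{\log\log\log n}\right). $$
The same is true of uniform sparsest cut, minimum bisection and minimum linear arrangement. As far as we know, this is the first inapproximability bound with an explicit rate of growth for any of the four problems under a standard worst-case assumption. It does not match the algorithm: an exponential gap remains.

The result comes from a reduction that turns an arbitrarily small constant gap for densest subgraph into a gap of $\Omega(\sqrt{L/\log L})$ for clustering, in time $n^{L^{O(L)}}$, for any $L$. We first develop two tools, a product inequality and a way of giving a cheap cut a gradient (Section~\ref{sec:basics}). We then describe the construction (Section~\ref{sec:construction}) and show that on negative instances it has no cheap balanced cut (Section~\ref{sec:analysis}). Passing from cuts to hierarchies gives the main theorem (Section~\ref{sec:hardness}), and the other objectives follow quickly (Section~\ref{sec:other}).

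\subsection*{Related work}

Dasgupta~\cite{D16} showed that exact minimization is NP-hard, and that an $\alpha$-approximation for uniform sparsest cut yields an $O(\alpha\log n)$-approximation for the cost. The latter was sharpened to $O(\alpha)$~\cite{CC17,CKMM19}, where one may take $\alpha=O(\sqrt{\log n})$~\cite{ARV09}. Constant ratios were excluded under the Small-Set Expansion Hypothesis~\cite{CC17,RP17}, building on~\cite{RST12}.

Hardness from worst-case assumptions came slowly. Khot's quasi-random PCP~\cite{K06} ruled out approximation schemes for bisection and densest subgraph, and later for uniform sparsest cut and linear arrangement~\cite{AMS11}, unless NP has randomized subexponential algorithms. A bound of $\Omega(\sqrt{\log\log n})$ was obtained for sparsest cut with {\it general} demands, from a strengthened Unique Games Conjecture~\cite{CKKRS06}. In 2026, OpenAI~\cite{O26} proved uniform sparsest cut NP-hard to approximate within every constant $C$, with no stated dependence of the running time on $C$. Bonnet~\cite{B26} carried this over to bisection, linear arrangement and width parameters; his Lemma~4 does the same for the clustering cost. Rashkovits~\cite{R26} deduced a $1+\delta$ gap for densest subgraph. This small gap is all we need from these preprints. Khot's theorem can replace it, at the price of a stronger complexity assumption.

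Our framework is taken from~\cite{O26}. Vertices are real-valued functions of an assignment, equal functions are identified after rounding, and the vertex measure comes from a sum of rare conjunctions with amplitudes at several scales. The idea of decoding a cut through a response that respects inclusion of predicates, including the constant predicate, is also from there. Our quantitative bound rests on three further steps: the product inequality of Lemma~\ref{lem:product}, a smoothing whose size is only singly exponential (Lemma~\ref{lem:gradient}), and a search through decision lists (Lemma~\ref{lem:search}). The principle behind the search, that bounded variation forces monotonicity at most scales, is familiar from coarse differentiation~\cite{LR10,CKN11}. The Cartesian power in Section~\ref{sec:hardness} follows Bonnet~\cite{B26}.

\section{Predicates, scores and their basic properties}
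\label{sec:basics}

\subsection{A variant of densest subgraph}

Fix an integer $d$ and a rational $0<\delta<1$. We will reduce from the following promise problem.
\begin{quote}
$\half(d,\delta)$

{\it Input:} A hypergraph $H=(X,\cE)$, with $|X|$ even and with edges of size at most $d$ (repeats allowed), and an integer $\ell$ with $\delta|\cE|\le\ell\le|\cE|$.

{\it Yes:} Some set of $|X|/2$ vertices contains at least $\ell$ edges.

{\it No:} Every set of at most $(1+\delta)|X|/2$ vertices contains at most $(1-\delta)\ell$ edges.
\end{quote}
We write $|H|$ for the size of the input. Two known results make this problem hard.

\begin{thm}
\label{thm:start}
\begin{enumerate}
\item[(a)] {\rm (\cite{O26}, through \cite[Theorem 2 and Section 3.7]{R26}.)} There is a $\delta_0>0$ for which the following is NP-hard. Given an integer $\ell$ and a graph whose degrees are all $12$ or $13$, decide whether some half of the vertices spans at least $\ell$ edges or every half spans fewer than $(1-\delta_0)\ell$.
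\item[(b)] {\rm (\cite{K06}.)} For every $\epsilon>0$ there are a $d$ and a randomized $2^{O(n^\epsilon)}$-time reduction from SAT to lists of $d$-tuples, in which each position is uniformly distributed over the vertices. If the formula is satisfiable, some half of the vertices contains at least a $1.5\cdot2^{-d}$ fraction of the tuples. If not, no half contains more than a $1.1\cdot 2^{-d}$ fraction.
\end{enumerate}
\end{thm}

In (a) we may assume $|\cE|/5\le\ell\le|\cE|$, since a random half spans at least $|\cE|/5$ edges on average. Adding $\delta|X|/2$ vertices to a set then adds at most $13\delta|X|/2\le6\delta\ell$ edges. So $\half(2,\delta)$ is NP-hard for $\delta\le\delta_0/7$. In (b), the added vertices meet at most a $d\delta/2$ fraction of the tuples, and we obtain $\half(d,2^{-d}/(10d))$.

\subsection{Conjunctions widen the gap}

An {\it assignment} $x$ gives a bit to every vertex and every edge of $H$. Consider the alphabet $\Sigma=\cE\sqcup X\sqcup\{*\}$. The letter $*$ is always true, a vertex $v$ is true if $x_v=1$, and an edge $e$ is true if $x_e=1$ and all its vertices are true. Order the letters by putting $*$ on top and $e\le v$ whenever $v\in e$.

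A word $R\in\Sigma^k$ stands for the conjunction of its letters, which is a $0$--$1$ function $R(x)$. Words are ordered coordinatewise, so $P\le R$ implies $P(x)\le R(x)$. In this case we call $R$ an {\it ancestor} of $P$. The symbol $P$ will always denote a word in $\cE^k$. Such a word has at most $(d+2)^k$ ancestors.

Let $\lambda=\delta^2/100$ and $\gamma=\lambda\delta/2$, and give the letters masses
$$ \rho(*)=\frac{1-\lambda}{2},\qquad \rho(e)=\frac{1-\lambda}{2\ell},\qquad \rho(v)=\frac{2\lambda}{|X|}. $$
Then $1\le\rho(\Sigma)\le1+1/\delta$. Define
$$ p=(\ell/|\cE|)^k,\qquad q=\rho(\Sigma)^k,\qquad \kappa=(1+\gamma)^{-k}, $$
and let $\pi$ be the probability distribution $\rho^{\otimes k}/q$ on $\Sigma^k$.

A yes-instance has an {\it intended assignment} $x$, which sets to one a dense half of the vertices and exactly $\ell$ edges inside it. Its true letters have total mass $1$. Therefore
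\begin{equation}
\Pr_{P\in\cE^k}(P(x)=1)=p,\qquad \Pr_{R\sim\pi}(R(x)=1)=1/q. \label{eq:intended}
\end{equation}
In a no-instance, no monotone function on words comes close to imitating this.

\begin{lemma}
\label{lem:product}
Suppose $H$ is a no-instance. Let $f:\cE^k\to[0,\infty)$ and $r:\Sigma^k\to[0,\infty)$ satisfy $f(P)\le r(R)$ whenever $P\le R$. Then, for uniform $P$,
$$ \E_P\, f(P)^2\ \le\ \kappa^2p\,\big(q\,\E_{R\sim\pi}\,r(R)\big)^2. $$
\end{lemma}
\begin{proof}
An equivalent statement is
\begin{equation}
\sum_R\rho^{\otimes k}(R)\,r(R)\ \ge\ (1+\gamma)^k\Big(\ell^{-k}\sum_Pf(P)^2\Big)^{1/2}. \label{eq:product}
\end{equation}
Start with $k=1$ and a nonempty set of $z^2\ell$ edges that cover $y|X|/2$ vertices. The ancestors of these edges have total mass
$$ (1-\lambda)\frac{1+z^2}{2}+\lambda y\ =\ (1-\lambda)\Big(z+\frac{(z-1)^2}{2}\Big)+\lambda y. $$
We claim this is at least $(1+\gamma)z$. If $|z-1|\le\delta/4$, then $z^2>1-\delta$, so $y>1+\delta\ge z+3\delta/4$. The mass is then at least $z+3\lambda\delta/4\ge(1+\gamma)z$. Otherwise $(z-1)^2/2\ge z\delta^2/40$, and $(1-\lambda)(1+\delta^2/40)\ge1+\gamma$.

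Apply the claim to each level set $\{f>s\}$, whose ancestors lie in $\{r>s\}$. Integrating over $s$ and using the triangle inequality in $\ell_2$ gives (\ref{eq:product}) for $k=1$.

For larger $k$, use the case $k=1$ on the functions
$$ f'(e)=(1+\gamma)^{k-1}\Big(\ell^{1-k}\sum_{P'}f(e,P')^2\Big)^{1/2},\qquad r'(a)=\sum_{R'}\rho^{\otimes(k-1)}(R')\,r(a,R'). $$
By induction, they satisfy $f'(e)\le r'(a)$ whenever $e\le a$.
\end{proof}

\subsection{Scores and tests}

A {\it score} is a real-valued function of the assignment. A {\it coloring} $F$ is a Borel map from scores to $\{0,1\}$. Eventually scores will be vertices and colorings will be cuts. Note that $F$ sees only the function, and not the formula used to write it down.

A {\it comparison} consists of a positive weight $w$ and a random pair of scores $\Psi,\Psi'$. We require the pair to depend multi-affinely on finitely many independent parameters, each uniform in $[0,1]$. A {\it test} is a finite list of comparisons. Any further random choice with finite range can be accommodated by listing its outcomes and multiplying the weights by their probabilities. For a given test, define
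$$ \val(F)=\sum w\,\Pr\big(F(\Psi)\ne F(\Psi')\big),\qquad \len(x)=\sum w\,\E|\Psi(x)-\Psi'(x)|, $$
with the sums running over its comparisons. If $\len(x)$ is small, then thresholding $\Psi(x)$ at a random level gives a coloring of small value.

\subsection{A cheap coloring has a gradient}

A {\it model of size $D$} consists of a random variable $\sigma$ with finite range, each value of which specifies:
\begin{itemize}
\item a nonempty set $S$ of at most $D$ bits of the assignment;
\item functions $f_1,\ldots,f_D:\{0,1\}^S\to[0,1]$ with $f_1\equiv1$, and a weight function $W:\{0,1\}^S\to[1,D]$;
\item multi-affine functions $a_1,\ldots,a_D:[0,1]^D\to[0,1]$.
\end{itemize}
The model generates the score $\Psi=\sum_ia_i(t)f_i$, where $t$ is uniform in $[0,1]^D$ and independent of $\sigma$. We write $[t_l\leftarrow s]$ for the substitution of $s$ for $t_l$, and $\partial_l\Psi$ for $\partial\Psi/\partial t_l$. For a signed measure $\nu$ on $\{0,1\}^S$, let $\nu(f)=\sum_y\nu(y)f(y)$ and $|\nu|(f)=\sum_y|\nu(y)|f(y)$.

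The next lemma supplies a test under which $F$ acts as though it had a gradient of bounded total variation. This will let us control derivatives in directions that are chosen after seeing $F$. Independent noise at each point of $\{0,1\}^S$ would do the job, but would take $2^D$ parameters. We get by with $O(D^2)$, by adding noise along only one branch of a binary tree.

\begin{lemma}
\label{lem:gradient}
Every model of size $D$ has a test with $\len(x)\le\E\,W(x)+1$ for all $x$, and with the following property. For each coloring $F$ there is a signed measure $\nu=\nu_{\sigma,t}$ on $\{0,1\}^S$ such that
\begin{enumerate}
\item[(i)] $\E\,|\nu|(W)\le\val(F)$;
\item[(ii)] for every $l$, and both for $u=t_l$ and for $u=1$,
$$ F(\Psi[t_l\leftarrow u])-F(\Psi[t_l\leftarrow0])=\int_0^u\nu[t_l\leftarrow s](\partial_l\Psi)\,ds+\err,\qquad \E|\err|\le2^{-D}\val(F). $$
\end{enumerate}
For each value of $\sigma$ the test has $2^{O(D)}$ comparisons, each with weight $2^{O(D^2)}$ and at most $5D^2$ parameters.
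\end{lemma}
\begin{proof}
Order the bits of $S$. For a binary string $y$ of length at most $|S|$, let $\chi_y$ indicate that these bits begin with $y$. We use $y'$ for a one-bit extension of $y$. For $|y|<|S|$, put $\omega_y=2^{-10D(|y|+1)}$ and
$$ Z_y=\omega_y\sum_{y'}\sum_{i=1}^D(\xi_{y',i}+\xi'_{y',i})\,f_i\chi_{y'}, $$
where the $\xi$ and $\xi'$ are fresh uniform parameters. Thus $\|Z_y\|_\infty\le2D\omega_y$. Let $\Psi_y$ be $\Psi$ plus the noise of all prefixes of $y$, including $y$ and the empty string $\emptyset$. For $b\in\{0,1\}$, let $\Psi^b_{y',i}=\Psi_y[\xi_{y',i}\leftarrow b]$. The test draws $\sigma$ and makes three kinds of comparison.
\begin{enumerate}
\item For each $y'$ of length $|S|$, compare $\Psi^0_{y',1}$ with $\Psi^1_{y',1}$, with weight $W(y')/\omega_y$.
\item For each shorter $y'$, each $i$ and each $b$, compare $\Psi^b_{y',i}$ with $\Psi^b_{y',i}+Z_{y'}$, with weight $2^D/\omega_y$.
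\item For each $\Psi'$ among $\Psi$ and the $\Psi[t_l\leftarrow b]$, compare $\Psi'$ with $\Psi'+Z_\emptyset$, with weight $2^D$.
\end{enumerate}
Scores of the first kind differ by $\omega_y\chi_{y'}$, so together they contribute $\E\,W(x)$ to the length. The other two kinds contribute at most $4D^22^{-8D}+6D^22^{-9D}\le1$.

Fix $\sigma$ and $t$, and average over the noise. The coefficients of $Z_y$ have a Lipschitz, compactly supported density. Hence $h\mapsto\E F(\Psi_y+h)$ is continuously differentiable on the span of the functions $f_i\chi_{y'}$. Call its derivative at zero $\nabla_y$; this is a linear functional on that span. Integrating out $\xi_{y',i}$ gives
$$ \nabla_y(f_i\chi_{y'})=\omega_y^{-1}\,\E\big[F(\Psi^1_{y',i})-F(\Psi^0_{y',i})\big]. $$
If $|y'|<|S|$, the same formula with $Z_{y'}$ added to both scores gives $\nabla_{y'}(f_i\chi_{y'})$.

Define $\nu(y')=\nabla_y(\chi_{y'})$ for $|y'|=|S|$. The comparisons of the first kind give (i). By linearity, we have the telescoping sum
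$$ \nabla_\emptyset(f_i)-\nu(f_i)=\sum_{0<|y'|<|S|}\big(\nabla_y(f_i\chi_{y'})-\nabla_{y'}(f_i\chi_{y'})\big). $$
So $\sum_i\E|\nabla_\emptyset(f_i)-\nu(f_i)|$ is at most $2^{-D}$ times the value of the comparisons of the second kind.

The identity in (ii) is exact if $F(\cdot)$ is replaced by $\E F(\cdot+Z_\emptyset)$ and $\nu$ by $\nabla_\emptyset$. The comparisons of the third kind bound the effect of the first replacement. The preceding estimate bounds the effect of the second, because $\partial_l\Psi$ is a combination of the $f_i$ with coefficients in $[-1,1]$.
\end{proof}

\section{The construction}
\label{sec:construction}

Let $L$ be a sufficiently large integer. Choose the least $k$ for which $\kappa\le L^{-7}$, and set
$$ g=\sqrt{L/\ln L},\qquad Q=\big\lceil\max\big(L,\,1/p,\,q,\,(d+2)^k\big)\big\rceil,\qquad B=Q^{10},\qquad D=B^{13L}. $$
Since $k=O(\log L)$, we have $Q=L^{O(1)}$ and $D=L^{O(L)}$. The constants in these bounds, and in running times, depend on $d$ and $\delta$. All others are absolute. We will use amplitudes and multiplicities
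$$ c_j=B^{-3(L+j)},\qquad m_j=\big\lceil 1/(Lpc_j^2)\big\rceil . $$

\subsection{The base score}

There are $L$ {\it levels}, and level $j$ has $m_j$ {\it slots}. Number the slots $r=1,\ldots,m$, level by level, and let $j(r)$ be the level of $r$. The base score is
$$ \Phi=\sum_{r=1}^m c_{j(r)}\,\beta_rU_rP_r, $$
where $\beta_r$ is a fair bit, $U_r$ is uniform in $[0,1]$, and $P_r$ is uniform in $\cE^k$, all independently. Its weight function is
$$ W_\Phi=1+\max_J\frac{1}{pB}\sum_{r\in J}P_r, $$
with the maximum taken over all runs $J$ of $B$ consecutive slots in one level.

\subsection{A tree of probes}

We would like to apply Lemma~\ref{lem:product} to the change in $F$ caused by adding one word to the score. The trouble is that $F$ need not be monotone. Suppose, however, that we knew the indicator $A$ of the set on which the gradient $\nu$ is positive. For $P\le R$, moving from $P$ to $AR$ raises the score inside this set and lowers it outside, so the move should not decrease $F$. Conversely, if for some guess $A$ the move does decrease $F$, then $\nu(P-AR)>0$, and $A+P-AR$ is a better guess. Our second score plants a tiny probe for every guess that this process might reach.

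Take a tree of depth $L$ in which each internal node has children numbered $0,1,\ldots,B$. It has at most $2(B+1)^L\le6B^L$ nodes. Children numbered $0$ are {\it idle}. Every other non-root node $v$ gets an independent {\it label}, made up of these independent parts:
\begin{itemize}
\item a pair $(P_v,R_v)$, where $P_v$ is uniform in $\cE^k$ and $R_v$ is a uniform ancestor of $P_v$;
\item a word $R'_v\sim\pi$;
\item a {\it mode}, uniform in $\{1,2,3,4\}$, and two numbers $U_v,\tau_v$, uniform in $[0,1]$.
\end{itemize}
Each node $v$ carries a $0$--$1$ function $A_v$. At the root it is zero. If $v$ has parent $u$, then $A_v=A_u$ when $v$ is idle, and otherwise
$$ A_v=A_u(1-R_v)+P_v,\qquad\mbox{so that}\qquad A_v-A_u=P_v-A_uR_v . $$
A non-root node also has a score $h_v$ and a {\it switch} $z_v$:
$$
\begin{array}{l|l|l}
 & h_v & z_v\\ \hline
\mbox{idle} & 0 & 1\\
\mbox{mode 1} & U_v\big(\tau_vP_v+(1-\tau_v)A_uR_v\big) & 1\\
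\mbox{mode 2} & U_vP_v & \tau_v\\
\mbox{mode 3} & U_vA_uR_v & \tau_v\\
\mbox{mode 4} & \tau_vA_uR'_v & 0
\end{array}
$$
For $v$ at depth $j\ge1$, define recursively
$$ \Theta_v=c_jh_v+z_v\sum_{v'\ \mathrm{child\ of}\ v}\Theta_{v'}. $$
Amplitudes fall by a factor of $B^3$ per level. So for $v$ at any depth $j\ge0$,
\begin{equation}
\Big\|\sum_{v'\ \mathrm{child\ of}\ v}\Theta_{v'}\Big\|_\infty\le c_j/B. \label{eq:subtree}
\end{equation}

Now pick a uniform slot $I_j$ in each level $j$. The {\it probed score} $\Psi$ is obtained from $\Phi$ by deleting the terms in slots $I_1,\ldots,I_L$ and adding $\Theta_v$ for every child $v$ of the root. Its weight function is
$$ W_\Psi=1+\max_u\frac{q}{B}\sum_{v}R'_v, $$
where $u$ ranges over internal nodes and $v$ over the non-idle children of $u$. We write $\Psi^{-v}$ for the result of replacing $\Theta_v$ by zero. This does not depend on any label at or below $v$.

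\subsection{The test}

We have $m\le B^{12L+1}$, and each word involves at most $Q$ bits. So $(\Phi,W_\Phi)$ and $(\Psi,W_\Psi)$ are both models of size $D$. In each, $\sigma$ collects the discrete choices and $t$ the continuous ones, and the $f_i$ are among $1$, $P_r$, $P_v$, $A_uR_v$ and $A_uR'_v$.

Our test consists of the tests of Lemma~\ref{lem:gradient} for these two models, together with one {\it stability comparison} for each labeled node. For $v$ at depth $j$, this compares
$$ \Phi\qquad\mbox{with}\qquad \Psi^{-v}+c_j\beta_{I_j}U_{I_j}P_{I_j}, $$
and has weight $B^{2L}$. From now on, $\val$ and $\len$ refer to the combined test.

\begin{lemma}
\label{lem:yes}
If $x$ is the intended assignment of a yes-instance, then $\len(x)\le16$ and $1/10\le\Var\,\Phi(x)\le1/3$.
\end{lemma}
\begin{proof}
Each of $W_\Phi(x)$ and $W_\Psi(x)$ is one plus a maximum of at most $D$ normalized sums. By (\ref{eq:intended}), each sum has mean $1$. It is at most $Q$, and by a Chernoff bound it exceeds $2$ with probability at most $e^{-B/(3Q)}$. Both weight functions therefore have mean at most $3+QDe^{-B/(3Q)}\le4$.

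The scores in a stability comparison differ by at most $c_0=B^{-3L}$, so these comparisons contribute at most $6$. The total length is at most $5+5+6$.

Finally, $\beta_rU_rP_r(x)$ has variance $p/6-p^2/16$, and $1/L\le pm_jc_j^2\le2/L$.
\end{proof}

\section{No-instances have no cheap balanced cut}
\label{sec:analysis}

Throughout this section, $H$ is a no-instance and $F$ is a coloring with $C=\val(F)\le L$. We will bound the variance of $F(\Phi)$ by revealing the slots one at a time.

Let $\cF_r$ be the information in the first $r$ slots, and let $\Phi^{-r}$ be $\Phi$ without its $r$th term. The {\it response} of slot $r$ to a fixed score $h$ is
$$ \varphi_r(h)=c_{j(r)}^{-1}\,\E\big[F(\Phi^{-r}+c_{j(r)}h)-F(\Phi^{-r})\ \big|\ \cF_{r-1}\big]. $$
Put $Y_r=\varphi_r(\beta_rU_rP_r)$. The martingale $\E[F(\Phi)\mid\cF_r]$ then has increments $c_{j(r)}(Y_r-\E[Y_r\mid\cF_{r-1}])$.

\subsection{Probes respond as slots do}

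For $1\le j\le L$ and $0\le b\le B$, let $\cG_{j,b}$ reveal:
\begin{itemize}
\item the indices $I_1,\ldots,I_L$ and the contents of all slots before $I_j$;
\item all labels at depth less than $j$;
\item the labels of those nodes at depth $j$ whose child number is at most $b$.
\end{itemize}
If $v$ is at depth $j$ and has child number $b\ge1$, its response is
$$ \psi_v(h)=c_j^{-1}\,\E\big[F(\Psi^{-v}+c_jh)-F(\Psi^{-v})\ \big|\ \cG_{j,b-1}\big]. $$
Below, $U$, $(P,R)$ and $R'$ denote fresh draws, distributed as in a label.

\begin{lemma}
\label{lem:stable}
With $v$ ranging over labeled nodes and $j$ denoting the depth of $v$,
$$ \sum_v\E\big(\psi_v(UP)-\varphi_{I_j}(UP)\big)^2\ \le\ 4LC/B^{2L}. $$
\end{lemma}
\begin{proof}
Let $\Delta=F(\Psi^{-v}+c_j\beta_{I_j}U_{I_j}P_{I_j})-F(\Phi)$. Fix all the labels, and all the indices other than $I_j$. Then $\Delta$ is a function of the slots, and it does not depend on $I_j$.

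For a slot $r$ of level $j$, let $\eta_r(h)$ be the expected change in $\Delta$, given $\cF_{r-1}$, when the $r$th term is changed from $0$ to $c_jh$. The variable $\eta_r(\beta_rU_rP_r)$ vanishes when $\beta_r=0$. So, conditionally on $\cF_{r-1}$, its second moment is at most twice its variance. Hence $\E\,\eta_r(UP)^2$ is at most four times the mean square of the $r$th martingale increment of $\Delta$. These increments are orthogonal, so the average of $\E\,\eta_r(UP)^2$ over the level is at most $4\E\Delta^2/m_j$.

Now $c_j(\psi_v(h)-\varphi_{I_j}(h))=\E[\eta_{I_j}(h)\mid\cG_{j,b-1}]$. By Jensen's inequality, the summand for $v$ is at most $4\E\Delta^2/(m_jc_j^2)\le4L\,\E\Delta^2$. The stability comparisons bound the sum of $\E\Delta^2$ over $v$ by $C/B^{2L}$.
\end{proof}

\subsection{Few levels respond}

For $\theta>0$, call slot $r$ {\it $\theta$-active} if $\Pr(|Y_r|>\theta\mid\cF_{r-1})>p/L^2$. The next lemma is the heart of the proof. It says that each active level uses up about $\theta$ of the gradient's total variation.

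\begin{lemma}
\label{lem:search}
For every $\theta\ge1/L$,
$$ \sum_{j=1}^L\Pr(\mbox{slot $I_j$ is $\theta$-active})\ \le\ \frac{16C}{\theta}+\frac{12}{L^2}. $$
\end{lemma}
\begin{proof}
Call level $j$ {\it positive} if $\Pr_{U,P}(\varphi_{I_j}(UP)>\theta)>p/L^2$. If $I_j$ is active, then level $j$ is positive either for $F$ or for $1-F$. So it suffices to bound the expected number of positive levels by $8C/\theta+6/L^2$.

Let $\nu$ be the gradient that Lemma~\ref{lem:gradient} provides for $\Psi$. Collect its $2D$ error terms into the variable
$$ \Gamma=|\nu|(W_\Psi)+\frac{B}{c_L}\sum|\err|,\qquad\mbox{which has}\qquad\E\,\Gamma\le2C. $$

\medskip\noindent{\it The search.}
We walk down the tree from the root $u_0$. At level $j$, let $v_1,\ldots,v_B$ be the labeled children of $u_{j-1}$, and put
$$ y_b=\one[v_b\mbox{ has mode 1}]\cdot\E\big[\nu(A_{v_b}-A_{u_{j-1}})\ \big|\ \cG_{j,b}\big]. $$
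If some $y_b$ exceeds $\theta/8$, the level {\it succeeds}. We then take $u_j=v_b$ for the first such $b$, and say that the level {\it gains} $y_b$. Otherwise $u_j$ is the idle child and the gain is zero.

The decision to take $v_b$ is determined by $\cG_{j,b}$. The expected total gain therefore telescopes to $\E\,\nu(A_{u_L})\le C$. In particular, the expected number of successful levels is at most $8C/\theta$. It remains to show that each level $j$ is positive but unsuccessful with probability at most $6/L^3$.

Fix $j$, and draw $b$ uniformly from $\{1,\ldots,B\}$, independently of everything else. Write $v=v_b$ and $A=A_{u_{j-1}}$, and let $\cG$ reveal $b$ and $\cG_{j,b-1}$. Let $N$ be the event that none of $y_1,\ldots,y_{b-1}$ exceeds $\theta/8$. Then $\cG$ determines $v$, $A$, $N$, and whether the level is positive. An unsuccessful level implies $N$, so we will bound the probability that the level is positive and $N$ holds.

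The walk visits only nodes whose switch is $1$. Thus $\Psi=\Psi^{-v}+\Theta_v$.

\medskip\noindent{\it Moving from $P$ to $AR$ rarely lowers the response.}
Fix $U_v=U$ and $(P_v,R_v)=(P,R)$. By varying $\tau_v$, we can take $\Theta_v$ from $c_jUAR$ to $c_jUP$ in three stages. Mode 3 switches the descendants of $v$ on, mode 1 slides $h_v$ from $UAR$ to $UP$, and mode 2 (run backwards) switches the descendants off. The endpoints match, since the labels and the functions $A$ below $v$ do not depend on the mode of $v$.

Apply Lemma~\ref{lem:gradient}(ii) to each stage, with $u=1$. In mode 1 the direction is $c_jU(A_v-A)$, and the integral has conditional mean $c_jU$ times that of $y_b$. In modes 2 and 3 the direction has sup-norm at most $c_j/B$, by (\ref{eq:subtree}). Each mode has probability $1/4$, so
$$ \E\Big[\big(\psi_v(UP)-\psi_v(UAR)-\theta/8\big)_+\ \Big|\ \cG\Big]\ \le\ 4\,\E\big[y_b\one[y_b>\theta/8]+\Gamma/B\ \big|\ \cG\big]. $$
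Since $b$ is uniform, the mean of $\one_N\,y_b\one[y_b>\theta/8]$ is $1/B$ times the expected gain at level $j$. Therefore
\begin{equation}
\E\Big[\one_N\big(\psi_v(UP)-\psi_v(UAR)-\theta/8\big)_+\Big]\ \le\ 12C/B. \label{eq:monotone}
\end{equation}

\medskip\noindent{\it The response to $AR'$ is small on average.}
Now use mode 4 and Lemma~\ref{lem:gradient}(ii) with $u=\tau_v$, letting $\tau_v$ play the role of $U$. The integral is at most $c_j\int_0^1|\nu[\tau_v\leftarrow s]|(R'_v)\,ds$ in absolute value, whatever $\tau_v$ may be. So for almost every $U$,
\begin{equation}
q\,\E_{R'}|\psi_v(UAR')|\ \le\ K+K'(U),\qquad\mbox{where}\qquad K=4q\,\E\big[|\nu|(R'_v)\ \big|\ \cG\big]. \label{eq:calibrated}
\end{equation}
Here $K'\ge0$ comes from the error term, and $\E K'(U)\le8qC/B$. Averaging over $b$ and using the definition of $W_\Psi$ gives $\E K\le4C$. Thus $K\le L^4$, except with probability $4/L^3$.

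\medskip\noindent{\it Applying the product inequality.}
Let $f_U(P)=\min_{R\ge P}|\psi_v(UAR)|$. If $N$ holds and $\varphi_{I_j}(UP)>\theta$, then one of the following must occur.
\begin{enumerate}
\item $|\psi_v(UP)-\varphi_{I_j}(UP)|>\theta/2$.
\item $N$ holds, and $\psi_v(UP)-\psi_v(UAR)>\theta/4$ for some $R\ge P$.
\item $K'(U)>1$.
\item $K'(U)\le1$ and $f_U(P)>\theta/4$.
\end{enumerate}
The first three are rare. Use Markov's inequality with Lemma~\ref{lem:stable}, with (\ref{eq:monotone}), and with the bound on $\E K'$, recalling that $P$ has at most $Q$ ancestors. Their total probability is at most
$$ \frac{16L^4}{B^{2L}}+\frac{96QL^2}{B}+\frac{8QL}{B}\ \le\ Q^{-6}. $$
For the fourth, fix $\cG$ and $U$ with $K\le L^4$ and $K'(U)\le1$. Lemma~\ref{lem:product}, with $r(R)=|\psi_v(UAR)|$, combines with (\ref{eq:calibrated}) to give
$$ \Pr_P\big(f_U(P)>\theta/4\big)\ \le\ \frac{16}{\theta^2}\,\kappa^2p\,(2L^4)^2\ \le\ \frac{64p}{L^4}\ \le\ \frac{p}{2L^2}. $$

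Suppose then that the level is positive, $N$ holds, and $K\le L^4$. Given $\cG$, one of the first three events must have occurred with probability at least $p/(2L^2)$. So this situation arises with probability at most $2L^2Q^{-6}/p\le2/L^3$. Adding the probability that $K>L^4$ gives $6/L^3$, as required.
\end{proof}

\subsection{Bounding the variance}

We also need to know that an active level cannot contribute too much. The gradient of the base score takes care of this.

\begin{thm}
\label{thm:variance}
If $H$ is a no-instance, then every coloring $F$ satisfies
$$ \Var\,F(\Phi)\ =\ O\left(\frac{\val(F)}{g}+\frac1{\sqrt L}\right). $$
\end{thm}
\begin{proof}
There is nothing to prove unless $C=\val(F)\le L$. Let $\nu$ now be the gradient for $\Phi$. Lemma~\ref{lem:gradient}(ii), applied to the parameter $U_r$, gives
\begin{equation}
c_{j(r)}^{-1}\,|F(\Phi)-F(\Phi^{-r})|\ \le\ \int_0^1|\nu[U_r\leftarrow s]|(P_r)\,ds+|\err_r|/c_L. \label{eq:oneterm}
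\end{equation}
Put $\Lambda=|\nu|(W_\Phi)+\sum_r|\err_r|/(pc_L)$, so that $\E\Lambda\le2C$. Let $\Lambda_r=\E[\Lambda\mid\cF_r]$ and $\Lambda_{r-1/2}=\E[\Lambda\mid\cF_{r-1},\beta_r,P_r]$. Conditioning (\ref{eq:oneterm}) on $\cF_r$ shows that
\begin{equation}
|Y_r|\ \le\ \Lambda_{r-1/2}+\Lambda_r. \label{eq:sup}
\end{equation}
Call $r$ {\it early} if slots $r,\ldots,r+B-1$ lie in one level. Given $\cF_{r-1}$, these slots are exchangeable. Averaging (\ref{eq:oneterm}) over them, and using the definition of $W_\Phi$, we get
\begin{equation}
\E\big[|Y_r|\ \big|\ \cF_{r-1}\big]\ \le\ p\Lambda_{r-1}\qquad\mbox{for early $r$.} \label{eq:mean}
\end{equation}

Let $r^*$ be the first integer $r\ge0$ by which the martingale $\Lambda_0,\Lambda_{1/2},\Lambda_1,\ldots$ has exceeded $g$, or $\infty$ if it never does. By Doob's inequality, $\Pr(r^*<\infty)\le2C/g$. Stopping the martingale of $F(\Phi)$ at $r^*$ gives
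$$ \Var\,F(\Phi)\ \le\ \Pr(r^*<\infty)+\sum_rc_{j(r)}^2\,\E\big[Y_r^2\,\one[r^*\ge r]\big]. $$
If $r^*\ge r$ and $|Y_r|>2g$, then $r^*=r$ by (\ref{eq:sup}). Since $c_{j(r)}|Y_r|\le1$, such outcomes contribute at most $\Pr(r^*<\infty)$ in all. Among the remaining outcomes, slots that are not early contribute at most $4g^2LBc_1^2\le1/L$.

Now let $r$ be early, suppose $r^*\ge r$, and write $\alpha(\theta)=\Pr(|Y_r|>\theta\mid\cF_{r-1})$. By (\ref{eq:mean}), $\theta\alpha(\theta)\le pg$. Hence
$$ \E\big[Y_r^2\,\one[|Y_r|\le2g]\ \big|\ \cF_{r-1}\big]\ \le\ \int_0^{2g}2\theta\alpha(\theta)\,d\theta\ \le\ \frac{2pg}{L}+\frac{4pg^2}{L^2}+2pg\int_{1/L}^{2g}\one[r\mbox{ is $\theta$-active}]\,d\theta. $$
Sum over $r$, using $m_jc_j^2\le2/(Lp)$ and Lemma~\ref{lem:search}. The early slots contribute at most
$$ \frac{4g}{L}+\frac{8g^2}{L^2}+\frac{4g}{L}\int_{1/L}^{2g}\Big(\frac{16C}{\theta}+\frac{12}{L^2}\Big)d\theta\ =\ O\Big(\frac gL+\frac{Cg\ln L}{L}\Big). $$
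Since $g\le\sqrt L$ and $(g\ln L)/L=1/g$, the theorem follows.
\end{proof}

\section{Hardness of approximating the cost}
\label{sec:hardness}

\subsection{A finite graph}

We first turn the test into a graph. Write $w(\partial S)$ for the weight of the edges leaving a set $S$.

\begin{lemma}
\label{lem:finite}
In time $|H|^{L^{O(L)}}$ we can construct a graph $(V_0,w_0)$ with rational weights, a probability measure $\mu$ on $V_0$, and a rational $h=\Theta(g)$, such that:
\begin{itemize}
\item in a yes-instance, some $S^*\subseteq V_0$ has $1/3\le\mu(S^*)\le2/3$ and $w_0(\partial S^*)\le1$;
\item in a no-instance, every $S\subseteq V_0$ has $\mu(S)(1-\mu(S))\le w_0(\partial S)/h+O(1/\sqrt L)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $M=2^{O(D^2)}$ be an integer that exceeds both $2^D$ and the total weight of the test. The {\it key} of a score $\Psi$ is the function $\lfloor M\Psi\rfloor/M$. Every score we use depends on at most $D$ bits and takes values in $[0,2D]$. Its key can be stored canonically, as a truth table on the bits that actually affect it.

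Round each continuous parameter down to a multiple of $1/M'$, one parameter at a time. With the assignment and the other parameters fixed, the score is affine in the parameter being rounded. So its key is constant on all but $2DM$ of the $M'$ intervals. Altogether, rounding alters the key with probability at most $2^D\cdot5D^2\cdot2DM/M'$. Choose $M'=2^{O(D^2)}$ to make this less than $1/(ML)$.

Let $V_0$ consist of the keys that arise from rounded parameters, and let $\mu$ be the distribution of the key of $\Phi$. Each comparison spreads its weight over pairs of keys, in proportion to their probabilities; this defines $w_0$. There are $|H|^{D^{O(1)}}$ outcomes to enumerate.

A set $S\subseteq V_0$ gives the coloring $F(\Psi)=\one[\mbox{the key of $\Psi$ is in $S$}]$. Conversely, any coloring that depends only on keys restricts to a set $S$. In both cases
$$ |w_0(\partial S)-\val(F)|\le2/L,\qquad|\mu(S)-\E F(\Phi)|\le1/L. $$
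The claim for no-instances now follows from Theorem~\ref{thm:variance}.

In a yes-instance with intended assignment $x$, pick $\vartheta$ uniformly within distance $0.1$ of $\E\,\Phi(x)$. Color a score by whether its key exceeds $\vartheta$ at $x$. By Lemma~\ref{lem:yes}, the expected value of this coloring is at most $5(\len(x)+1)\le85$. So some $\vartheta$ gives a cut of weight at most $86$. The terms of $\Phi(x)$ are independent and bounded by $c_1$, and their total variance is at least $1/10$. By the Berry--Esseen theorem, the cut has measure between $1/3$ and $2/3$ for every $\vartheta$. Finally, divide all weights by $86$.
\end{proof}

\subsection{From cuts to hierarchies}

One cheap cut is not enough for a cheap tree, since the two sides must be split as well. A Cartesian power supplies the next few splits, and pendant leaves make the rest negligible.

\begin{thm}
\label{thm:gap}
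Fix $d$ and $\delta$. Given an instance $H$ of $\half(d,\delta)$ and a sufficiently large $L$, we can deterministically construct, in time $|H|^{L^{O(L)}}$, a weighted graph $G$ on $n\ge|H|$ vertices and a number $h=\Theta(\sqrt{L/\log L})$ such that:
\begin{itemize}
\item in a yes-instance, some tree has $\cost_G(T)\le9n$;
\item in a no-instance, every cut with at least $n/3$ vertices on each side has weight at least $h/20$, and every tree has $\cost_G(T)\ge hn/40$.
\end{itemize}
\end{thm}
\begin{proof}
Let $s=\lceil\log_{3/2}L\rceil$, $V_1=V_0^s$ and $\mu_1=\mu^{\otimes s}$. Suppose two tuples $v,v'$ differ only in coordinate $i$. Join them with weight $w_0(v_i,v'_i)\prod_{i'\ne i}\mu(v_{i'})$. Call these weights $w_1$, and let $\bar w$ be their sum.

Pick the least integer $N\ge100\cdot3^s|H|\,|V_1|(1+\bar w)$. To form $G$, attach $\lfloor N\mu_1(v)\rfloor$ pendant leaves to each $v\in V_1$, by edges of weight $h/N$. A set $S\subseteq V_1$, together with its leaves, has between $N\mu_1(S)$ and $N\mu_1(S)+|V_1|$ vertices. In particular $n\ge N$.

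In a yes-instance, split according to whether $v_1\in S^*$, then whether $v_2\in S^*$, and so on. Keep each leaf with its neighbor. A cluster at depth $i\le s$ has measure $a$ between $3^{-i}$ and $(2/3)^i$, and so it has at most $2Na$ vertices. For $i<s$ its split cuts weight at most $a$. These splits therefore cost at most $\sum_i2N(2/3)^i\le6N$ in all. Next, in each cluster of depth $s$, separate the leaves from the vertices of $V_1$. This costs at most $2N(2/3)^sh\le2N$. Finish arbitrarily, at a cost of at most $|V_1|\bar w\le N$.

In a no-instance, recall that the variance of a function on a product space is at most the sum of its expected variances along the coordinates. Applying Lemma~\ref{lem:finite} along each line, we get for all $S\subseteq V_1$ that
$$ \mu_1(S)(1-\mu_1(S))\ \le\ w_1(\partial S)/h+O(s/\sqrt L). $$
Suppose a cut with at least $n/3$ vertices per side had weight below $h/20$. It would separate fewer than $N/20$ leaves from their neighbors. Each side would then meet $V_1$ in a set of measure at least $1/3-1/20-1/100>1/4$. By the last display, the cut would have weight at least $(3/16-o(1))h$, a contradiction.

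By \cite[Lemma 11]{D16}, every tree $T$ yields a cut with at least $n/3$ vertices per side whose weight, divided by the product of the two sizes, is at most $27\,\cost_G(T)/(4n^3)$. That product is at most $n^2/4$. Hence $\cost_G(T)\ge(16n/27)(h/20)\ge hn/40$.
\end{proof}

It only remains to choose $L$.

\begin{thm}
\label{thm:main}
There is a constant $c>0$ with the following property. Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{(\log n)^{O(1)}})$, no polynomial-time or quasi-polynomial-time algorithm approximates $\min_T\cost_G(T)$ on $n$-vertex graphs within a factor of
$$ c\,\frac{\sqrt{\log\log n}}{\log\log\log n}. $$
\end{thm}
\begin{proof}
Start from the NP-hard problem $\half(2,\delta)$ given by Theorem~\ref{thm:start}(a). Take $L=\Theta(\log\log|H|/\log\log\log|H|)$, with a constant small enough that the reduction of Theorem~\ref{thm:gap} runs in time $|H|^{\log|H|}$. Then $\log\log n=\Theta(\log\log|H|)$. The two cases differ by a factor of $h/360=\Theta(\sqrt{\log\log n}/\log\log\log n)$.
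\end{proof}

Theorem~\ref{thm:gap} itself uses no hardness result, so we may equally start from Theorem~\ref{thm:start}(b). A quasi-polynomial blowup of size $2^{O(n^\epsilon)}$ is $2^{n^{O(\epsilon)}}$. Thus, independently of \cite{O26,R26}, a ratio of $o(\sqrt{\log\log n}/\log\log\log n)$ would place NP in $\mathrm{BPTIME}(2^{n^\epsilon})$ for every $\epsilon>0$.

\section{Other cost functions}
\label{sec:other}

The same graphs are hard for several related objectives. One is Dasgupta's generalized cost, in which $|\leaves(T[i\vee j])|$ is replaced by $f(|\leaves(T[i\vee j])|)$.

\begin{cor}
The conclusion of Theorem~\ref{thm:main} also holds, on weighted graphs, for uniform sparsest cut, minimum linear arrangement and minimum bisection. It holds as well for the generalized cost with $f(x)=x^\alpha$, for any fixed $\alpha>0$, with $c$ depending on $\alpha$.
\end{cor}
\begin{proof}
An approximation algorithm for uniform sparsest cut gives one for the cost, with only a constant factor lost in the ratio~\cite{CC17,CKMM19}. For the other problems we use the graph of Theorem~\ref{thm:gap}.

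The left-to-right order of a tree's leaves is a linear arrangement of value at most $\cost_G(T)$. So a yes-instance has an arrangement of value $9n$ or less. The value of an arrangement is the total weight of its prefix cuts. In a no-instance, the middle third of these already contribute $\Omega(hn)$.

For bisection in a yes-instance, list the clusters of depth $s$ from left to right and cut the list in the middle. At most one cluster is divided. It has at least $3^{-s}N\ge2|V_1|$ vertices, so we can keep all its vertices from $V_1$ on one side. Every cut edge is then a pendant edge of this cluster, or is cut at one of its ancestors. The weight is at most $h(2/3)^s+\sum_i(2/3)^i\le4$, against $h/20$ in a no-instance.

For $f(x)=x^\alpha$, take $s=\lceil\alpha^{-1}\log_{3/2}L\rceil$, and enlarge $N$ so that $N\ge|V_1|\bar w^{1/\alpha}$. The tree in the proof of Theorem~\ref{thm:gap} then costs at most
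$$ (2N)^\alpha\Big(\sum_i(2/3)^{\alpha i}+h(2/3)^{\alpha s}\Big)+N^\alpha\ =\ O_\alpha(n^\alpha). $$
By \cite[Lemma 13]{D16}, every tree costs at least $f(n/3)$ times the weight of some cut with at least $n/3$ vertices per side. In a no-instance this is $\Omega_\alpha(hn^\alpha)$.
\end{proof}

\end{document}
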